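\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsthm,amsmath,amscd}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\K}{\mathrm K}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\KSp}{\mathrm{KSp}}
\newcommand{\KM}{\mathrm K^{\mathrm M}}
\newcommand{\KMW}{\mathrm K^{\mathrm{MW}}}
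\renewcommand{\H}{\mathrm H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\title{Vector bundles on noetherian surfaces and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify vector bundles of rank $3$ on every noetherian affine scheme of
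dimension at most $3$, by computing the image and the fibres of the Chern class
map in terms of motivic cohomology. Neither normality nor a base field is
required. Under a bound on cohomological dimensions, satisfied for instance by
flat families of surfaces over $W(\overline{\F}_p)$, we prove that the Chern
class map is bijective in every rank, including rank $2$ and residue
characteristic $2$. The main inputs are a patching theorem relative to motivic
cohomology and \'etale descent for the fibre of the forgetful map on symplectic
$K$-theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of a vector bundle on an affine scheme is recorded by its Chern
classes? For smooth varieties of dimension at most $3$ over an algebraically
closed field, the Chern classes determine the bundle and can be chosen freely.
This is due to Murthy and Swan for surfaces \cite{MS}, to Mohan Kumar and Murthy
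in rank $3$ on threefolds \cite{MKM}, and to Asok and Fasel in rank $2$ on
threefolds when the characteristic is not $2$ \cite{AF}. The examples of Mohan
Kumar \cite{MK} rule out such a statement in dimension $4$.

Fasel and Yakerson \cite{FY} recently treated bundles of rank equal to the
dimension on normal affine surfaces and threefolds over an algebraically closed
field, using the motivic cohomology of Elmanto and Morrow \cite{EM}. They expect
that normality is unnecessary, and they ask whether rank $2$ bundles on singular
threefolds are determined by their Chern classes.

In this paper we remove both normality and the base field. Bouis
\cite{Bouis1,Bouis2} has extended the groups
$\H^{i,j}(X)=\H^i_{\mathrm{mot}}(X,\Z(j))$ and their projective bundle formula to
all qcqs schemes. Writing $\Vect_r(X)$ for the set of isomorphism classes of rank
$r$ bundles, we therefore have a \emph{Chern class map}
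\[
(c_1,\dots,c_r)\colon\Vect_r(X)\longrightarrow\prod_{i=1}^r\H^{2i,i}(X).
\]
In this generality it need not be injective or surjective (Example \ref{ex}), so
the problem is to compute its image and its fibres. The answer involves the
differential $\partial\colon\H^{3,2}(X)\to\H^{6,3}(X)$ of the motivic spectral
sequence and, for a bundle $E$, the homomorphism
\[
\Delta_E\colon\K_1(X)\longrightarrow\H^{7,4}(X)/6,\qquad
\beta\longmapsto\sum_{i=1}^4c_i(\beta)\,c_{4-i}(E).
\]
Here $c_i(\beta)\in\H^{2i-1,i}(X)$ are the Chern classes on $\K_1$.

\begin{thmx}\label{thm:A}
Let $X$ be a noetherian affine scheme of dimension at most $3$, and let $E$ be a
vector bundle of rank $3$ on $X$.
\begin{enumerate}
\item For every $(a_1,a_2)\in\H^{2,1}(X)\times\H^{4,2}(X)$, the third Chern
classes of the rank $3$ bundles with $c_1=a_1$ and $c_2=a_2$ form exactly one
coset of $2\H^{6,3}(X)$.
\item The stable isomorphism classes of rank $3$ bundles with the same Chern
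classes as $E$ form a torsor under $\H^{6,3}(X)[2]/\im\partial$.
\item The isomorphism classes of rank $3$ bundles stably isomorphic to $E$ form
a torsor under $\coker\Delta_E$.
\end{enumerate}
Thus the Chern class map is bijective in rank $3$ if and only if $\H^{6,3}(X)$
is $2$-divisible, its $2$-torsion is the image of $\partial$, and every
$\Delta_E$ is onto.
\end{thmx}

Our second result gives conditions under which these obstructions disappear, and
it covers all ranks. Let $\dim_pF$ denote the $p$-cohomological dimension of a
field $F$, modified as in \cite{KK} when $p=\operatorname{char}F$. We call $X$
\emph{small} if its \'etale $2$-cohomological dimension is at most $4$ and
$\dim_2\kappa(x)\le3$ for all $x\in X$.

\begin{thmx}\label{thm:B}
Let $X$ be a small noetherian affine scheme of dimension at most $3$ such that
$X\otimes\F_2$ is quasi-excellent. Suppose that $\dim_3\kappa(\eta)\le3$ for the
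generic point $\eta$ of each component of dimension $3$. Then the Chern class
map is a bijection for every $r\ge1$.
\end{thmx}

\begin{corx}\label{cor:C}
Let $R$ be a field or an excellent Dedekind domain, and let $X$ be an affine
$R$-scheme of finite type and of dimension at most $3$. Suppose that
\[
\dim X_s+\dim_p\kappa(s)\le3
\]
for $p=2,3$ and every nonempty fibre $X_s$. Then the Chern class map is a
bijection for every $r\ge1$.
\end{corx}

The corollary applies, with arbitrary singularities, to flat affine schemes of
relative dimension $2$ over $W(\overline{\F}_p)$, over $\C[[t]]$ or over
$\Z[\frac16,\mu_{6^\infty}]$. It also applies to affine arithmetic surfaces over
the integers of a totally imaginary number field. The special case where $R$ is
an algebraically closed field answers both questions of \cite{FY}, in every
characteristic. We do not compute the fibres in rank $2$ when the hypotheses of
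Theorem \ref{thm:B} fail.

Parts (1) and (2) of Theorem \ref{thm:A} follow the strategy of \cite{MKM,FY}.
In \cite{FY} the key point is that the third piece of the motivic filtration is
generated by smooth points, and an unpublished proof by Morrow which avoids
normality is reported there. A noetherian scheme need not have any regular closed
point, and we use a local vanishing theorem instead.

For smooth varieties, part (3) is due to Du \cite{Du}, who adapted the
topological method of James and Thomas. Our proof builds on Schlichting's
homology stability theorem and on his Zariski obstruction theory for singular
rings \cite{Sch17}. To show that every cohomology class is realized by a bundle,
we prove a version of his representability theorem relative to a cohomology
theory that is not homotopy invariant. The argument also allows finite residue
fields.

In rank $2$ we pass through symplectic $K$-theory, as in \cite{FRS,AF}. Syed
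\cite[Theorem 4.3]{Syed} showed that, on a singular threefold over an
algebraically closed field of characteristic not $2$, stably free modules of rank
$2$ are governed by the kernel of $\KSp_0\to\K_0$. We prove that this kernel and
its twisted forms vanish for the schemes of Theorem \ref{thm:B}. Invariance under
henselian pairs reduces this to a computation on a dense open subset, where
\'etale descent is available.

\subsection*{Structure of the paper}
Section \ref{sec:mot} collects what we need about motivic cohomology, and Section
\ref{sec:chern} gives the stable classification. Section \ref{sec:patch} contains
the patching theorem, which is used in Section \ref{sec:three} to complete the
proof of Theorem \ref{thm:A}. Section \ref{sec:symp} compares symplectic and
ordinary $K$-theory. Theorem \ref{thm:B} and its corollary are proved in Section
\ref{sec:two}.

\subsection*{Notation and conventions}
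Throughout, $X=\Spec A$ is noetherian of dimension at most $3$. For a field $F$
of characteristic $p$, the inequality $\dim_pF\le n$ means that $[F:F^p]\le p^n$
and $\H^1_{\et}(F',\Omega^n_{\log})=0$ for all finite extensions $F'/F$. In any
characteristic it implies $\KM_{n+1}(F)/p=0$, by the theorems of Rost--Voevodsky
and Bloch--Gabber--Kato.

Sheaves of spaces or spectra are meant in the $\infty$-categorical sense. A
spectrum is $n$-connective (resp.\ $n$-truncated) if its homotopy groups vanish
in degrees $<n$ (resp.\ $>n$). A functor on rings is finitary if it commutes with
filtered colimits.

The word \emph{generically} means: over the generic points of the components of
dimension $3$. The residue fields of these points are infinite. A Zariski or
Nisnevich abelian sheaf whose stalks vanish over all $x$ with
$\dim\overline{\{x\}}>n$ has no cohomology in degrees $>n$ \cite[1.2.5]{KS}. Hence:
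\begin{enumerate}
\item[$(*)$] The functor $\H^3(X,-)$ is right exact. It takes a generically zero
morphism to zero, and a generically surjective morphism to a surjection.
\end{enumerate}

\section{Recollection on motivic cohomology}\label{sec:mot}

Bouis constructs a multiplicative filtration $F^\bullet\K$ of non-connective
$K$-theory by finitary Nisnevich sheaves, with graded pieces $\Z(j)[2j]$. It is
complete on noetherian schemes of finite dimension \cite[Theorem C]{Bouis1}. We
write $p_j\colon F^j\K\to\Z(j)[2j]$ for the projections, and we use the following
properties.

\begin{enumerate}
\item[(M1)] (low weights) We have $\Z(0)\simeq\mathrm R\Gamma_{\mathrm{cdh}}(-,\Z)$,
and there is a map $\mathrm R\Gamma_{\Nis}(-,\Gm)[-1]\to\Z(1)$ which is an
isomorphism in degrees $\le3$ \cite[Theorem D]{Bouis1}.
\item[(M2)] (vanishing) If $Y$ is noetherian of dimension $d$, then
$\H^{i,j}(Y)=0$ for $i>j+d$ \cite[Theorem G]{Bouis2}. Hence $F^j\K(Y)$ is
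$(j-d)$-connective.
\item[(M3)] (local rings) Left Kan extension of the classical filtration from
smooth $\Z$-algebras gives a filtration $F^\bullet_{\mathrm{lis}}$ on connective
$K$-theory, which maps to $F^\bullet\K$. For a local ring $R$, the spectrum
$F^j_{\mathrm{lis}}(R)$ is $j$-connective and the $j$-th graded piece is
$(\tau^{\le j}\Z(j)(R))[2j]$. Moreover $\H^{j+1,j}(R)=0$ for $j\ge1$. See
\cite[\S3]{Bouis1} and \cite[Corollaries 2.10 and 2.12]{Bouis2}.
\item[(M4)] (finite coefficients) For a prime $p$ there are fibre sequences
\begin{gather*}
\Z/p(j)\to\Z/p(j)^{\syn}\to L_{\mathrm{cdh}}\tau^{>j}\Z/p(j)^{\syn},\\
\mathrm R\Gamma_{\et}(-,\iota_!\mu_p^{\otimes j})\to\Z/p(j)^{\syn}\to\Z/p(j)^{\mathrm{BMS}},
\end{gather*}
where $\iota$ is the inclusion of the locus where $p$ is invertible
\cite[Theorem 5.10]{Bouis1}, \cite[Remark 8.4.4]{BL}. On rings,
$\Z/p(j)^{\mathrm{BMS}}$ lies in degrees $\le j+1$, and it is obtained from the
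functors $(\bigwedge^i\mathbb L_{-/\Z})/p$ by finitely many shifts and
extensions. For a henselian pair $(B,I)$, the fibre of
$\Z/p(j)^{\syn}(B)\to\Z/p(j)^{\syn}(B/I)$ lies in degrees $\le j$. See
\cite[\S5]{AMMN} and \cite{Gabber}.
\item[(M5)] (rational coefficients) For a nilpotent ideal $I\subset B$, the
functors $\Q(j)$ and $\mathbb L\Omega^{<j}_{(-)_\Q/\Q}[-1]$ have the same fibre
on $B\to B/I$. This follows from \cite[Theorem B]{Bouis1} and the nil-invariance
of Hodge-completed derived de Rham cohomology over $\Q$.
\end{enumerate}

The next lemma replaces the use of smooth closed points.

\begin{lm}\label{lm:local}
Let $R$ be a noetherian local ring of dimension at most $3$, and let $j\ge3$.
Then $F^j\K(R)$ is $j$-connective, and $\H^{i,j}(R)=0$ for $i>j$.
\end{lm}

\begin{proof}
For $j\ge0$ let $C^j$ be the cofibre of $F^j_{\mathrm{lis}}(R)\to F^j\K(R)$. It is
$(j-3)$-connective by (M2) and (M3), and $C^0=\tau_{<0}\K(R)$. By (M3), the
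quotient $C^j/C^{j+1}$ is $(j-2)$-truncated for $j\ge1$ and $(-1)$-truncated for
$j=0$.

Let $n\ge0$. If $\pi_{n+1}(C^j/C^{j+1})\ne0$, then $n\le j-3$, and so
$\pi_nC^{j+1}=0$. In all cases $\pi_nC^{j+1}\to\pi_nC^j$ is therefore injective.
Since $\pi_nC^0=0$, we get $\pi_nC^j=0$ for all $j$. For $j\ge3$ the spectrum
$C^j$ is connective, hence zero, and (M3) gives both assertions.
\end{proof}

\begin{lm}\label{lm:nil}
The map $\H^{i,j}(X)\to\H^{i,j}(X_{\mathrm{red}})$ is bijective for $i\ge j+2$.
\end{lm}

\begin{proof}
Let $C$ be the fibre of $\Z(j)(X)\to\Z(j)(X_{\mathrm{red}})$. As cdh sheaves are
nil-invariant, (M4) shows that $C/p$ lies in degrees $\le j$ for all $p$. The
same holds for $C\otimes\Q$ by (M5). For $i\ge j+2$ the group $\H^i(C)$ is thus
both torsion free and torsion.
\end{proof}

\begin{lm}\label{lm:symbols}
If $R$ is a local ring with infinite residue field, then the symbol map
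$\KM_j(R)/n\to\H^j(R,\Z/n(j))$ is onto for all $j,n\ge1$.
\end{lm}

\begin{proof}
By (M3) the target is $\H^{j,j}(R)/n$, and every class comes from a class $z$ in
the classical motivic cohomology of a local essentially smooth $\Z$-algebra $S$.
We may take the residue field of $S$ large enough for $\KM_j(S)$ to agree with
improved Milnor $K$-theory. Let $F$ be the fraction field of $S$. The image of
$z$ in $\KM_j(F)$ is unramified, so it comes from $\KM_j(S)$ by the exactness of
the Gersten complex at $\KM_j(F)$ \cite{Kerz,Lueders}. We conclude because
$\H^j(S,\Z/n(j))\to\H^j(F,\Z/n(j))$ is injective \cite[Theorem 1.2]{Geisser}.
\end{proof}

\begin{prop}\label{prop:divisible}
If $X$ is small, then $\H^{6,3}(X)$ is uniquely $2$-divisible.
\end{prop}

\begin{proof}
Let $R$ be a henselian local ring of an \'etale $X$-scheme, with residue field
$\kappa$. By (M4), the complexes $\Z/2(3)^{\syn}(R)$ and
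$\Z/2(3)^{\syn}(\kappa)$ have the same cohomology in degrees $>3$. This
cohomology vanishes because $\dim_2\kappa\le3$. By Lemma \ref{lm:local} and (M4),
the map $\Z/2(3)\to\Z/2(3)^{\syn}$ is then an equivalence on $X_{\Nis}$. The
second sequence in (M4) shows that $\Z/2(3)^{\syn}(X)$ lies in degrees $\le4$.
Hence $\H^5(X,\Z/2(3))=\H^6(X,\Z/2(3))=0$, which gives the result.
\end{proof}

\section{Motivic Chern classes and the stable classification}\label{sec:chern}

The projective bundle formula \cite[Theorem F]{Bouis2} provides universal classes
$c_i\in\H^{2i,i}(B\GL_n)$, which vanish for $i>n$. Gillet's construction
\cite{Gillet} turns them into maps of Zariski sheaves of spaces
\[
c_i\colon\Omega^\infty\K\longrightarrow\Omega^\infty\Z(i)[2i]
\]
satisfying the Whitney formula. We construct these on finitely generated rings
and extend them by filtered colimits. For a field $F$, the product formula for
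Chern classes shows that
\begin{equation}\label{eq:factorial}
\KM_i(F)\to\K_i(F)\xrightarrow{c_i}\H^{i,i}(F)=\KM_i(F)
\quad\text{is multiplication by }(-1)^{i-1}(i-1)!.
\end{equation}

Let $\SK_0(X)$ be the group of classes with rank zero and trivial determinant. By
(M2), the map $p_3\colon\pi_0F^3\K(X)\to\H^{6,3}(X)$ is bijective. Its inverse
defines an edge map $\epsilon\colon\H^{6,3}(X)\to\K_0(X)$.

\begin{prop}\label{prop:stable}
There is an exact sequence
\[
\H^{3,2}(X)\xrightarrow{\partial}\H^{6,3}(X)\xrightarrow{\epsilon}\SK_0(X)
\xrightarrow{c_2}\H^{4,2}(X)\to0,
\]
and $c_3\circ\epsilon$ is multiplication by $2$.
\end{prop}

\begin{proof}
On smooth varieties over $\overline\Q$, the map $p_0$ is the rank, $p_1$ is the
determinant on $\pi_0$ and on $\pi_1$, and $p_2=-c_2$ on $\pi_0$; see
\cite[\S\S4--5]{FY}. We transfer these facts by means of universal examples.
Every unit is pulled back from $\mathbb G_{m,\Z}$, so
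$p_1\colon\K_1\to\H^{1,1}$ is onto on any scheme. Together with (M1), this shows
that $\pi_0F^2\K\to\pi_0F^1\K\to\K_0$ are injective.

Every bundle on $X$ is pulled back from the tautological bundle $\mathcal U$, of
rank $n$ say, on a Grassmannian $\mathrm{Gr}$ over $\Z$. We have
$\H^{2i,i}(\Z)=0$ for $i>0$. The projective bundle formula, applied to the flag
variety, then shows that $\H^{2i,i}(\mathrm{Gr})$ injects into
$\H^{2i,i}(\mathrm{Gr}_{\overline\Q})$. Consider the classes $[\mathcal U]$,
$[\mathcal U]-n$ and $[\mathcal U]-[\det\mathcal U]-(n-1)$. They show that
$\pi_0F^2\K(X)=\SK_0(X)$ and that $p_2=-c_2$ on this group. The required sequence
is now the homotopy sequence of $F^3\K\to F^2\K\to\Z(2)[4]$, since
$\pi_{-1}F^3\K(X)=0$.

For the last assertion we may assume that $X$ is reduced, by Lemma \ref{lm:nil}.
We compare the two pointed maps
\[
c_3,\ 2p_3\colon\Omega^\infty F^3\K\longrightarrow\Omega^\infty\Z(3)[6]
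\]
of sheaves on $X_{\Zar}$. Both sheaves are $2$-connected by Lemma \ref{lm:local}.
For a pointed $2$-connected sheaf $\cF$ on $X$, there is a natural bijection
$\pi_0\cF(X)\cong\H^3(X,\pi_3\cF)$. The two maps agree generically on $\pi_3$ by
\eqref{eq:factorial}, so they agree on $\H^3$ by $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, parts (1) and (2)]
By Serre's splitting theorem \cite{Bass}, stable isomorphism classes of rank $3$
bundles are the same as classes of rank $3$ in $\K_0(X)$. Choose a line bundle
$L$ with $c_1(L)=a_1$ and a class $\alpha\in\SK_0(X)$ with $c_2(\alpha)=a_2$. Then
$[L]+2+\alpha$ has first two Chern classes $a_1,a_2$. By the Whitney formula and
Proposition \ref{prop:stable}, two classes of rank $3$ have the same $c_1$ and
$c_2$ exactly when they differ by some $\epsilon(z)$. Their third Chern classes
then differ by $2z$. Since $\ker\epsilon=\im\partial$, both statements follow.
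\end{proof}

\section{Patching and the plus construction}\label{sec:patch}

We first isolate the property of a functor that makes Quillen's patching argument
\cite{Quillen} work.

\begin{defn}
A functor from $A$-algebras to spaces or spectra is \emph{admissible} if it is a
finitary Zariski sheaf and if it takes each square
\begin{equation}\label{eq:square}
\begin{CD}
B\times_{B_f}B_f[u]@>>>B_f[u]\\
@VVV@VV{u=0}V\\
B@>>>B_f
\end{CD}
\end{equation}
to a cartesian square. Here $f\in B$, and $u$ is a finite set of variables.
\end{defn}

Admissible functors are closed under finite limits.

\begin{lm}\label{lm:admissible}
The functors $\K$ and $\Z/p(j)$ are admissible.
\end{lm}

\begin{proof}
Let $C$ be the fibre product in \eqref{eq:square}. Then $C_f=B_f[u]$, and $f$
acts invertibly on the kernel of $C\to B$. So $C\to B$ becomes an equivalence
after derived reduction modulo $f$. Perfect complexes supported on $V(f)$ are
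therefore the same over $C$ and $B$, and the localization sequence gives the
claim for $\K$.

Likewise $\bigwedge^i\mathbb L_{C/\Z}\to\bigwedge^i\mathbb L_{B/\Z}$ is an
equivalence modulo $f$. As $\bigwedge^i\mathbb L_{-/\Z}$ commutes with inverting
$f$, it takes \eqref{eq:square} to a cartesian square. So does
$\Z/p(j)^{\mathrm{BMS}}$, by (M4). The two remaining terms in (M4) are
$\mathrm R\Gamma_{\et}(-,\iota_!\mu_p^{\otimes j})$ and
$L_{\mathrm{cdh}}\tau^{>j}\Z/p(j)^{\syn}$. They are coconnective finitary cdh
sheaves, and they invert $V\to V/\mathfrak p$ for every prime $\mathfrak p$ of a
henselian valuation ring $V$. They thus satisfy henselian v-excision, hence
Milnor excision by \cite[Theorem 3.3.4]{EHIK}. Finally, \eqref{eq:square} is a
Milnor square.
\end{proof}

\begin{lm}\label{lm:quillen}
Let $\cF$ be an admissible functor from $B$-algebras to spaces, and let
$t=(t_1,\dots,t_q)$. If $x\in\pi_0\cF(B[t])$ is extended from the base Zariski
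locally on $\Spec B$, then it is extended from $B$.
\end{lm}

\begin{proof}
Suppose that $x$ is extended over $B_f$. Set $D=B[t]$ and $u=(u_1,\dots,u_q)$.
The points $x(t+u)$ and $x(t)$ of $\cF(D[u])$ agree at $u=0$, and they are joined
by a path over $D_f[u]$. After correcting this path by a loop coming from
$\cF(D_f)$, we may assume that it is constant at $u=0$. The two points then have
the same class over $D\times_{D_f}D_f[u]$. This ring is the colimit of $D[u]$
along $u\mapsto fu$. Hence $x(t+f^Nu)=x(t)$ in $\pi_0\cF(D[u])$ for large $N$.

By substitution, $x((b+af^N)t)=x(bt)$ for all $a,b\in B$. Now let $f$ run through
a finite family $f_i$ generating the unit ideal, and write $1=\sum a_if_i^N$. We
obtain $x(t)=x(0)$.
\end{proof}

For a space $Y$, let $Y^+$ be its nullification with respect to all finite
acyclic complexes. This functor commutes with filtered colimits and does not
change spaces with solvable fundamental groups. The map $Y\to Y^+$ is acyclic and
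kills all finitely generated perfect subgroups of $\pi_1$. For a local ring $R$,
the group $\SL_3(R)$ is normally generated by such a subgroup. So is $\SL_2(R)$
if the residue field has more than three elements. Thus $B\GL_3(R)^+$, and in the
latter case $B\SL_2(R)^+$, are the usual plus constructions.

Let $G$ be either $\GL_3$ or $\SL(A\oplus L)$ for a line bundle $L$. Let
$\Bun_G(B)$ be the groupoid of $G$-torsors over $B$. These are the bundles of
rank $3$, or the bundles $P$ of rank $2$ with an isomorphism $\det P\cong L_B$.
This functor is admissible by Milnor patching. Let $\cP$ be the sheaf on
$X_{\Zar}$ associated with $U\mapsto B(G(U))^+$. It receives a map from $\Bun_G$,
and its stalk at a local ring $R$ is $BG(R)^+$.

For $\cY=*$, the following construction is that of \cite[Theorem 6.15]{Sch17}.

\begin{thm}\label{thm:retract}
Let $\cY$ be an admissible functor with a morphism $\Bun_G\to\cY$. Suppose that,
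for each local ring $R$ of $X$, the elementary matrices of $G(R[t])$ are trivial
in $\pi_1\cY(R[t])$. Then there is a factorization
\[
\Bun_G\to\cP\to\cB\to\cY
\]
of sheaves on $X_{\Zar}$ such that $\pi_0\Bun_G(X)\to\pi_0\cB(X)$ is bijective.
If $\cY=*$, the stalks of $\cB$ are the spaces $BG(R[\Delta^\bullet])$.
\end{thm}

\begin{proof}
Let $B[\Delta^q]$ be the coordinate ring of the algebraic $q$-simplex over $B$.
Let $\cB_q(B)$ be the union of those components of
\[
\Bun_G(B[\Delta^q])\times_{\cY(B[\Delta^q])}\cY(B)
\]
which meet the image of $\Bun_G(B)$. This defines a simplicial space over
$\cY(B)$ with $\cB_0=\Bun_G$. The degeneracy $\pi_0\cB_0\to\pi_0\cB_q$ is onto by
definition and has a retraction. So the simplicial set $\pi_0\cB_\bullet(B)$ is
constant.

For $y\in\cY(B)$, the fibre $\cF_y$ of $\Bun_G\to\cY$ over $y$ is an admissible
functor on $B$-algebras. A point of the fibre product above $y$ is a point of
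$\cF_y(B[\Delta^q])$. It belongs to $\cB_q(B)$ exactly when its class is extended
from $B$. This condition is local by Lemma \ref{lm:quillen}, so $\cB_q$ is a
Zariski sheaf.

Set $\cB=|\cB_\bullet|$. Geometric realization preserves a cartesian square of
simplicial spaces when the $\pi_0$ of the base is constant. Hence $\cB$ satisfies
the Mayer--Vietoris property for coverings of an affine scheme by two principal
open subsets, and therefore Zariski descent on affine schemes. Both facts are
recalled in \cite[\S\S3--4]{AHW1}. By construction
$\pi_0\cB(X)=\pi_0\Bun_G(X)$.

For a local ring $R$, the group $\pi_1\cB(R)$ is the coequalizer of
$\pi_1\cB_1(R)\rightrightarrows G(R)$. By hypothesis the elementary matrix
$e_{ij}(at)$ lifts to $\pi_1\cB_1(R)$, so $e_{ij}(a)$ is trivial in
$\pi_1\cB(R)$. This group is thus abelian, and $\cB\to\cB^+$ is an equivalence on
stalks. Applying the plus construction to $B(G(-))\to\cB$ and sheafifying gives
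the map $\cP\to\cB$. The last assertion is clear from the construction.
\end{proof}

\begin{lm}\label{lm:obstruction}
Let $f\colon\cP\to\cY$ and $g\colon\cP\to\cB$ be morphisms of sheaves of spaces
on $X_{\Zar}$. Suppose that the fibres of $f$ on stalks are connected, and that
they are $2$-connected at the points with infinite residue field.
\begin{enumerate}
\item If $\ker\pi_3f\subset\ker\pi_3g$ generically, then two elements of
$\pi_0\cP(X)$ with the same image under $f$ have the same image under $g$.
\item If the fibres are simply connected at all points, then
$\pi_0\cP(X)\to\pi_0\cY(X)$ is onto.
\end{enumerate}
\end{lm}

\begin{proof}
Points with finite residue field are closed. If a sheaf of groups has trivial
stalks at all other points, its sections have finite support, so it is flasque.

For (1), let $e\in\cP(X)$, and let $\cF$ be the fibre of $f$ over $f(e)$, pointed
by $e$. Then $\H^1(X,\pi_1\cF)$ and $\H^2(X,\pi_2\cF)$ are trivial. Every section
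of $\cF$ therefore lifts to its $2$-connected cover, and so comes from
$\H^3(X,\pi_3\cF)$. The map from this group to $\pi_0\cB(X)$ factors through
$\H^3(X,\pi_3(\cB,g(e)))$. The morphism $\pi_3\cF\to\pi_3(\cB,g(e))$ is
generically zero, and we conclude by $(*)$.

For (2), let $\cF$ be the fibre over a section of $\cY$. The obstructions to
finding a section of $\cF$ lie in $\H^{i+1}(X,\pi_i\cF)$ for $i\ge2$. They vanish
by flasqueness for $i=2$, and for dimension reasons for $i\ge3$.
\end{proof}

\section{Bundles of rank three}\label{sec:three}

Let $\cK\subset\Omega^\infty\K$ be the part of rank $3$, and set
$\cZ=\Omega^\infty\Z/6(4)[8]$. In this section $\cY$ is the fibre of
$c_4\colon\cK\to\cZ$. It is admissible by Lemma \ref{lm:admissible}, and its
fundamental groups are solvable. A nullhomotopy of $c_4$ on $B\GL_3$ gives a
morphism $\Bun_{\GL_3}\to\cY$. Elementary matrices of size $3$ generate a perfect
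group, so Theorem \ref{thm:retract} applies. We write $f\colon\cP\to\cY$ for the
resulting map.

\begin{lm}\label{lm:stalks}
Let $R$ be a local ring of $X$. The fibre of $f\colon B\GL_3(R)^+\to\cY(R)$ is
simply connected. It is $2$-connected if the residue field is infinite. If $R$ is
an infinite field, then $\pi_3f$ is injective.
\end{lm}

\begin{proof}
Let $\Phi$ be the fibre of $B\GL_3(R)^+\to B\GL(R)^+$. The fibre of $f$ is the
fibre of the induced map $\Phi\to\Omega\cZ(R)$. By Lemma \ref{lm:local}, the
space $\Omega\cZ(R)$ is $2$-connected, with third homotopy group
$\H^4(R,\Z/6(4))$. The group $\K_2(R)$ is generated by Steinberg symbols
\cite{DS}, and these come from $\H_2(\SL_3(R))$. So $\Phi$ is simply connected,
which gives the first assertion.

Suppose that the residue field is infinite, and omit $R$ from the notation. By
\cite[Theorem 5.37]{Sch17}, we have $\H_i(\SL_n,\SL_{n-1})=0$ for $i<n$, and
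$\H_n(\SL_n)\to\H_n(\SL_n,\SL_{n-1})$ is onto for even $n$. It follows that
$\Phi$ is $2$-connected and that $\pi_3\Phi=\H_4(\SL,\SL_3)$ is a quotient of
$\H_4(\SL)$. In particular $R^\times$ acts trivially on $\pi_3\Phi$. Hence
\[
\pi_3\Phi\cong\H_4(\GL,\GL_3)\cong\KM_4(R).
\]
The second isomorphism is the theorem of Nesterenko and Suslin \cite{NS}. It
identifies $\{a_1,\dots,a_4\}$ with the product of the classes
$a_i\in\H_1(R^\times)$ in the diagonal torus of $\GL_4$.

As $\cZ(R)$ is $3$-connected, the map $\pi_3\Phi\to\H^4(R,\Z/6(4))$ is given by
evaluating $c_4$ on $\H_4(\GL,\GL_3)$. On the torus, $c_4$ is the product of the
four first Chern classes. So this map is the symbol map up to sign, and it is
onto by Lemma \ref{lm:symbols}. This proves the second assertion.

If $R$ is an infinite field, the kernel of the symbol map is $6\KM_4(R)$. The
composite $\KM_4(R)\to\K_4(R)\to\pi_3\Phi$ is multiplication by $\pm6$ \cite{NS}.
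Thus $\pi_3\Phi$ and $\pi_4\cZ(R)$ have the same quotient by the image of
$\K_4(R)$. These quotients are the kernels of the maps from $\pi_3B\GL_3(R)^+$
and from $\pi_3\cY(R)$ to $\K_3(R)$. So $\pi_3f$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, part (3)]
Isomorphism classes of bundles are the same on $X$ and $X_{\mathrm{red}}$, and
$\K_1(X)\to\K_1(X_{\mathrm{red}})$ is onto. By Lemma \ref{lm:nil} we may
therefore assume that $X$ is reduced.

By Lemma \ref{lm:stalks} and Lemma \ref{lm:obstruction}, applied with
$g=\mathrm{id}$, the map $\pi_0\cP(X)\to\pi_0\cY(X)$ is bijective. Consider the
sequence
\[
\Vect_3(X)\to\pi_0\cP(X)\to\pi_0\cB(X)\to\pi_0\cY(X)
\]
of Theorem \ref{thm:retract}. Any two consecutive maps compose to a bijection, so
all three are bijections.

It remains to compute the fibre of $\pi_0\cY(X)\to\pi_0\cK(X)$ over $[E]$. By the
homotopy sequence of $\cY\to\cK\to\cZ$, it is a torsor under the cokernel of
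\[
\K_1(X)\cong\pi_1(\cK(X),E)\xrightarrow{c_4}\pi_1\cZ(X)=\H^7(X,\Z/6(4)).
\]
The target is $\H^{7,4}(X)/6$, because $\H^{8,4}(X)=0$. The Whitney formula
$c(E+\beta)=c(E)c(\beta)$ identifies the map with $\Delta_E$.
\end{proof}

\section{\texorpdfstring{Symplectic $K$-theory}{Symplectic K-theory} of small schemes}\label{sec:symp}

In this section $X$ is small and reduced, and $X\otimes\F_2$ is quasi-excellent.
These conditions pass to reduced closed subschemes. Fix a line bundle $L$. For an
affine $X$-scheme $Y$, let $\KSp(Y)$ be the group completion of the groupoid of
bundles with a nondegenerate alternating form with values in $L_Y$. Its underlying
space satisfies Nisnevich descent, whether or not $2$ is invertible, by \cite{HS}
and \cite[Corollary 4.4.2]{CHN}. We write $\widetilde{\KSp}_0$ for the classes of
rank zero. Our goal is the following result.

\begin{thm}\label{thm:symp}
The forgetful map $\widetilde{\KSp}_0(X)\to\SK_0(X)$ is injective, and its
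composite with $c_2\colon\SK_0(X)\to\H^{4,2}(X)$ is onto.
\end{thm}

We work with Nisnevich sheaves of spectra, and let $\cV$ be the fibre of
$\tau_{\ge2}\KSp\to\tau_{\ge2}\K$. For a local ring we have $\KSp_0=\Z$ and
$\KSp_1=0$. Moreover $\KSp_2\to\K_2$ is onto, since Steinberg symbols lift. Thus
$\cV$ is $2$-connective, and there is an exact sequence
\begin{equation}\label{eq:V}
\KSp_1(X)\to\SK_1(X)\to\pi_0\cV(X)\to\widetilde{\KSp}_0(X)\to\SK_0(X)\to\pi_{-1}\cV(X).
\end{equation}
The forgetful map factors through the homotopy fixed points $\K^{hC_2}$ of the
duality. We denote by $\rho\colon X_{\et}\to X_{\Nis}$ the change of topology. For
an open immersion $\iota\colon U\to X$ we set
\[
\Gamma_!(U)=\mathrm R\Gamma_{\Nis}(X,\iota_!\iota^*(\cV/2)).
\]

\begin{lm}\label{lm:odd}
If $2$ is invertible on $U$, then $\pi_n\Gamma_!(U)=0$ for $n\le0$.
\end{lm}

\begin{proof}
Let $\cE$ be the \'etale hypersheafification of $\cV/2$ on $U$. Schemes \'etale
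over $X$ have $2$-cohomological dimension at most $6$, so all descent spectral
sequences below converge. We use the homotopy fixed point theorem
\cite[Theorem 2.2]{BKSO}. It implies that $\KSp/2\to(\K/2)^{hC_2}$ has
$(-1)$-truncated fibre on finite-dimensional noetherian $\Z[\frac12]$-algebras
whose residue fields have bounded $2$-cohomological dimension.

We first show that $\cE$ is $5$-connective. Let $R$ be a strictly henselian local
ring of $U$. There are homomorphisms $R\leftarrow R_0\to\C$, where $R_0$ is
$\overline\Q$ or a strict henselization of $\Z$ at an odd prime. By the rigidity
theorems of Gabber and Suslin, they induce equivalences on connective $K$-theory
modulo $2$. By the homotopy fixed point theorem they also induce equivalences on
$\cV/2$. Over $\C$, the comparison theorems of Suslin and Karoubi
\cite{Suslin,Karoubi} identify the homotopy groups of $\cV/2$ with the mod $2$
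homotopy groups of $\mathrm{SU}/\Sp$. This space is $4$-connected, which proves
the claim.

We next show that $\cV/2\to\rho_*\cE$ is an equivalence on $U$. Call a sheaf on
$U_{\Nis}$ \emph{good} if the map to its \'etale hypersheafification has
$0$-truncated fibre. Good sheaves are closed under fibres and extensions. They
include the $0$-truncated sheaves and the \'etale hypersheaves. The sheaf $\K/2$
is good by rigidity and the Quillen--Lichtenbaum theorem \cite{RO}, because the
residue fields have $2$-cohomological dimension at most $3$. Homotopy fixed
points preserve $0$-truncated spectra. So the map from $\KSp/2$ to the hypersheaf
$((\K/2)^{\et})^{hC_2}$ has $0$-truncated fibre, and $\KSp/2$ is good. The sheaves
$\Z/2$ and $(\tau_{\le0}\K)/2$ are $0$-truncated, and $\Gm[1]/2$ is good by Kummer
theory. Taking fibres, we find that $\cV/2$ is good.

On the other hand, $\cV/2$ is $2$-connective. So is $\rho_*\cE$, since $\cE$ is
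$5$-connective and the stalks of $\rho_*$ are computed by Galois cohomology of
the residue fields. The fibre of $\cV/2\to\rho_*\cE$ is thus $1$-connective and
$0$-truncated, hence zero.

The same description of stalks gives $\iota_!\rho_*\cE\simeq\rho_*\iota_!\cE$.
Hence $\Gamma_!(U)=\mathrm R\Gamma_{\et}(X,\iota_!\cE)$. This spectrum is
$1$-connective, as $X$ has $2$-cohomological dimension at most $4$.
\end{proof}

In characteristic $2$ we begin with fields. The map from $\KSp$ to $\K^{hC_2}$
induces maps
\begin{equation}\label{eq:toK}
\cV\to\operatorname{fib}(\K^{hC_2}\to\K)=(\Omega^\sigma\K)^{hC_2}\to\Omega\K,
\end{equation}
where $\sigma$ is the sign representation. The proof of the next lemma extends
the computation for perfect fields in \cite[\S3.1]{Nine}.

\begin{lm}\label{lm:field2}
Let $F$ be a field of characteristic $2$ with $[F:F^2]\le8$. Then \eqref{eq:toK}
induces an isomorphism $\pi_2\cV(F)/2\cong\K_3(F)/2$, and $\pi_3(\cV(F)/2)=0$.
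\end{lm}

\begin{proof}
The group $\KM_n(F)$ has no $2$-torsion by Izhboldin's theorem, and
$\KM_n(F)\to\K_n(F)$ has uniquely $2$-divisible kernel and cokernel \cite{GL}. In
particular $\K_n(F)$ is uniquely $2$-divisible for $n\ge4$. The duality acts on
$\KM_n(F)$ by $(-1)^n$. So the Tate group $\widehat\H^s(C_2,\K_n(F))$ is
$\KM_n(F)/2$ if $s\equiv n\pmod2$, and is zero otherwise. The Tate spectral
sequence therefore degenerates. The odd homotopy groups of $\K(F)^{tC_2}$ vanish,
and $\pi_0\K(F)^{tC_2}$ has a finite multiplicative filtration with graded ring
$\KM_*(F)/2$.

We use the following facts from \cite{Nine}. The symmetric Grothendieck--Witt
spectrum of $F$ is $\K(F)^{hC_2}\times_{\K(F)^{tC_2}}\mathrm L^s(F)$, and it agrees
with $\KSp(F)$ in degrees $\ge2$. The map $\mathrm L^s(F)\to\K(F)^{tC_2}$ is
$2$-periodic. The odd $L$-groups vanish, and $\mathrm L^s_0(F)$ is the Witt ring
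$W(F)$ of symmetric bilinear forms.

The ring map $W(F)\to\pi_0\K(F)^{tC_2}$ induces the rank and the discriminant on
the first two graded pieces. It is therefore compatible with the filtration by
powers of the fundamental ideal $I$, and the composite
\[
\KM_n(F)/2\twoheadrightarrow I^n/I^{n+1}\to\KM_n(F)/2
\]
is the identity. As $I^4=0$, the ring map is bijective. Hence
$\mathrm L^s(F)\simeq\K(F)^{tC_2}$, and $\KSp_n(F)\cong\pi_n\K(F)^{hC_2}$ for
$n\ge2$.

For $n\ge2$ we can now compute $\pi_n\cV(F)$ by the fixed point spectral sequence
of $\Omega^\sigma\K(F)$. It is the subgroup $\K_{n+1}(F)^-$ on which the duality
acts by $-1$. The group $\K_4(F)^-$ is uniquely $2$-divisible. The map
$\KM_3(F)\to\K_3(F)^-$ has uniquely $2$-divisible kernel and cokernel. Both
assertions follow.
\end{proof}

\begin{lm}\label{lm:even}
If $U$ is regular of characteristic $2$ and $L$ is trivial on $U$, then
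$\pi_n\Gamma_!(U)=0$ for $n\le0$.
\end{lm}

\begin{proof}
The symplectic $K$-theory space is homotopy invariant on smooth $\F_2$-algebras
\cite[Corollary 1.3]{Sch25}. By Morel's theorems \cite{Morel}, the kernel and the
cokernel of $\pi_2\cV/2\to\pi_3\K/2$ are then strictly $\A^1$-invariant sheaves on
smooth $\F_2$-schemes. Restriction to a dense open subset is injective for such
sheaves. By Popescu's theorem, their value on a regular henselian local
$\F_2$-algebra injects into their value on its fraction field. Lemma
\ref{lm:field2} and \cite{GL} now give isomorphisms
\[
\pi_2(\cV/2)\cong\pi_3\K/2\cong\Omega^3_{\log}\quad\text{on }U_{\Nis}.
\]

On $U$ we have $\Z/2(3)^{\syn}=\mathrm R\rho_*\Omega^3_{\log}[-3]$. The proof of
Proposition \ref{prop:divisible} thus shows that
$\mathrm R^q\rho_*\Omega^3_{\log}=0$ for $q>0$. Consequently
\[
\H^i_{\Nis}(X,\iota_!\pi_2(\cV/2))=\H^i_{\et}(\overline U,\iota_!\Omega^3_{\log}).
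\]
This group vanishes for $i\ge2$, because the closure $\overline U$ is a
noetherian affine scheme of characteristic $2$ \cite[X, 5.1]{SGA4}. Finally,
$\iota_!\pi_3(\cV/2)$ is generically zero by Lemma \ref{lm:field2}, so its $\H^3$
vanishes. No other term of the descent spectral sequence contributes in degrees
$n\le0$.
\end{proof}

\begin{prop}\label{prop:Vdiv}
The groups $\pi_0\cV(X)$ and $\pi_{-1}\cV(X)$ are $2$-divisible.
\end{prop}

\begin{proof}
The complement of the closure of $X[\frac12]$ is reduced and quasi-excellent of
characteristic $2$. Choose a dense regular open subset of it on which $L$ is
trivial, and let $U$ be the disjoint union of this subset and $X[\frac12]$. Then
$U$ is dense in $X$, and $\pi_n\Gamma_!(U)=0$ for $n\le0$ by Lemmas \ref{lm:odd}
and \ref{lm:even}. By $(*)$, the group $\pi_{-1}\cV(X)/2=\H^3(X,\pi_2\cV/2)$ is a
quotient of $\pi_{-1}\Gamma_!(U)$, so it is zero.

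For $\pi_0$ we use noetherian induction. Let $i\colon Z\to X$ be the reduced
complement of $U$, and assume that $\pi_0\cV(Z)$ is $2$-divisible. Let $X^h$ be
the henselization of $X$ along $Z$. Restriction from $X^h$ to $Z$ is bijective on
$\SK_0$, $\widetilde{\KSp}_0$ and $\SK_1$, and it is onto on $\KSp_1$. Indeed,
bundles, alternating forms and isomorphisms between them lift along henselian
pairs, and $\SK_1$ is unchanged by dividing out an ideal in the Jacobson radical.
These four functors are finitary. The five lemma applied to \eqref{eq:V} gives
\[
\varinjlim_{X'}\pi_0\cV(X')\cong\pi_0\cV(Z),
\]
where $X'$ runs through the affine \'etale neighbourhoods of $Z$.

Any $x\in\pi_0\cV(X)$ thus becomes divisible by $2$ on some $X'$. Its image in
$\pi_0(\cV(X)/2)$ then vanishes in $\pi_0\mathrm R\Gamma(Z,i^*(\cV/2))$, and so
comes from $\pi_0\Gamma_!(U)=0$. Hence $x$ is divisible by $2$.
\end{proof}

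\begin{proof}[Proof of Theorem \ref{thm:symp}]
Let $N$ be the kernel of the forgetful map. It is $2$-divisible by \eqref{eq:V}
and Proposition \ref{prop:Vdiv}. We show that it is killed by a power of $2$. No
residue field of $A$ is formally real, so $-1=a_1^2+\dots+a_m^2$ in $A$. Choose
anticommuting symmetric integral matrices $J_1,\dots,J_m$ of size $2^m$ with
$J_i^2=1$. Then $T=\sum a_iJ_i$ satisfies $T^tT=-1$. If $\bar x$ is obtained from
$x\in\KSp_0(X)$ by changing the sign of the forms, the matrix $T$ shows that
$2^mx=2^m\bar x$. But $x+\bar x$ is the hyperbolic class on the image of $x$ in
$\K_0(X)$. Hence $2^{m+1}N=0$, and so $N=0$.

For the second assertion, set $\cM=\pi_3F^3\K$. By Lemma \ref{lm:local} there are
maps $F^3\K\to\tau_{\ge2}\K\to\cV[1]$ on $X_{\Nis}$. They identify the composite
\[
\H^{6,3}(X)\xrightarrow{\epsilon}\SK_0(X)\to\pi_{-1}\cV(X)
\]
with the map $\H^3(X,\cM)\to\H^3(X,\pi_2\cV)$. For an infinite field $F$ we have
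$\cM(F)=\KM_3(F)$, and $\KSp_3(F)\to\K_3(F)/\KM_3(F)$ is onto \cite{HT}. So the
cokernel of $\cM(F)\to\pi_2\cV(F)$ is the kernel of
$\KSp_2(F)=\KMW_2(F)\to\K_2(F)$, which is $I^3(F)$. Generically this is killed by
$2$, since $2I^3(F)\subset I^4(F)=0$.

By $(*)$, the cokernel of $\H^{6,3}(X)\to\pi_{-1}\cV(X)$ is killed by $2$. It is
also $2$-divisible, so it vanishes. By \eqref{eq:V}, every class in $\SK_0(X)$ is
then symplectic modulo the image of $\epsilon$. We conclude by Proposition
\ref{prop:stable}.
\end{proof}

\section{Bundles of rank two}\label{sec:two}

A rank $2$ bundle with an isomorphism $\det P\cong L$ is the same as a symplectic
bundle of rank $2$ with values in $L$. It remains to recover it from its class in
$\KSp_0(X)$. In characteristic different from $2$, the following lemma is a
consequence of the computation of $\pi_2^{\A^1}(\SL_2)$ in \cite{AF}.

\begin{lm}\label{lm:twelve}
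Let $F$ be an infinite field with $\KM_4(F)/6=0$. Then the map
\[
\pi_3B\Sp_2(F[\Delta^\bullet])\to\pi_3B\Sp(F[\Delta^\bullet])
\]
is injective.
\end{lm}

\begin{proof}
By \cite{AHW2}, the homotopy groups of $B\Sp_{2n}(F[\Delta^\bullet])$ are the
values on $F$ of the $\A^1$-homotopy sheaves of $B\Sp_{2n}$. The quotient
$\Sp_{2n}/\Sp_{2n-2}\simeq\A^{2n}\smallsetminus0$ is $(2n-2)$-connected, with
first homotopy sheaf $\KMW_{2n}$ \cite{Morel}. So the kernel in question is the
cokernel of
\[
e\colon\pi_4B\Sp_4(F[\Delta^\bullet])\to\KMW_4(F),
\]
and the source of $e$ surjects onto $\pi_4B\Sp(F[\Delta^\bullet])$.

The hypothesis gives $I^4(F)=0$ by the Arason--Pfister theorem, and hence
$\KMW_4(F)=\KM_4(F)$. As the top Chern class is the Euler class, $e$ is then
$\pm c_4$. For $x\in\KM_4(F)$, the hyperbolic class on $x$ has image $2x$ in
$\K_4(F)$. Its fourth Chern class is $-12x$ by \eqref{eq:factorial}. Since
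$\KM_4(F)$ is $6$-divisible, $e$ is onto.
\end{proof}

\begin{prop}\label{prop:cancel}
Suppose that $X$ is reduced and that $\KM_4(\kappa(\eta))/6=0$ for the generic
point $\eta$ of each component of dimension $3$. Then two symplectic bundles of
rank $2$ with the same class in $\KSp_0(X)$ are isomorphic.
\end{prop}

\begin{proof}
Let $G=\SL(A\oplus L)$, and let $g\colon\cP\to\cB$ be given by Theorem
\ref{thm:retract} with target a point. Let $\cY$ be the part of rank $2$ of
$\Omega^\infty\KSp$. Its stalks are the simply connected spaces $B\Sp(R)^+$, so
$\Bun_G\to\cY$ factors through a map $f\colon\cP\to\cY$ with connected fibres.

If $R$ has infinite residue field, then $\H_i(\Sp_{2n}(R),\Sp_{2n-2}(R))=0$ for
$i<2n$ \cite{SchSp}. The fibre of $f$ at $R$ is therefore $2$-connected. For a
field $F$, the map $B\Sp_2(F)^+\to B\Sp(F[\Delta^\bullet])$ factors through both
$f$ and $g$. So $\ker\pi_3f\subset\ker\pi_3g$ generically, by Lemma
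\ref{lm:twelve}. By Lemma \ref{lm:obstruction}(1), the two bundles have the same
class in $\pi_0\cB(X)=\pi_0\Bun_G(X)$.
\end{proof}

We can now prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lm:nil} and (M1) we may assume that $X$ is reduced. The case $r=1$
is (M1). The group $\H^{6,3}(X)$ is uniquely $2$-divisible by Proposition
\ref{prop:divisible}. By parts (1) and (2) of Theorem \ref{thm:A}, the first three
Chern classes give a bijection on the classes of any fixed rank in $\K_0(X)$. We
also have $\H^{2i,i}(X)=0$ for $i\ge4$. The case $r\ge4$ thus follows from the
splitting and cancellation theorems of Serre and Bass \cite{Bass}.

The hypotheses imply that $\KM_4/6$ vanishes generically. By Lemma
\ref{lm:local} and $(*)$,
\[
\H^{7,4}(X)/6=\H^3_{\Zar}(X,\mathcal H^4(\Z(4))/6)=0.
\]
The case $r=3$ follows from Theorem \ref{thm:A}.

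Let $r=2$, and let $P$ and $Q$ have the same Chern classes. Both have $c_3=0$, so
$[P]=[Q]$ in $\K_0(X)$. Choose isomorphisms $\det P\cong L\cong\det Q$. Then
$[P]=[Q]$ in $\KSp_0(X)$ by Theorem \ref{thm:symp}, and $P\cong Q$ by Proposition
\ref{prop:cancel}.

Finally, let $L$ be a line bundle and $a_2\in\H^{4,2}(X)$. By Theorem
\ref{thm:symp} there is $x\in\widetilde{\KSp}_0(X)$ with $c_2(x)=a_2$. Write
$x=[M]-n[H]$, where $H=A\oplus L$ is the hyperbolic plane and $n\ge1$. A
symplectic bundle of rank at least $4$ has a unimodular element by Serre's
theorem, and so splits off a copy of $H$. We may thus take $n=1$. Then $M$ has
rank $2$, and the Whitney formula gives $c_1(M)=c_1(L)$ and $c_2(M)=a_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
For a field extension, $\dim_p$ increases by at most the transcendence degree
\cite{KK}. This gives the conditions on the residue fields. Every affine scheme
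\'etale over a fibre $X_s$ has $2$-cohomological dimension at most $3$
\cite[X and XIV]{SGA4}. If $R$ is a field, we are done by Theorem \ref{thm:B}.

Otherwise, let $\eta$ be the generic point of $\Spec R$, and let $\cF$ be a
$2$-primary torsion sheaf on $X_{\et}$. For a closed point $s$, let $X^h$ be the
henselization of $X$ along $X_s$. The scheme $X^h\smallsetminus X_s$ is a
filtered limit of affine \'etale $X_\eta$-schemes, and
$\H^i(X^h,\cF)=\H^i(X_s,\cF)$ by \cite{Gabber}. By excision,
$\H^i_{X_s}(X,\cF)=0$ for $i\ge5$. The exact sequence
\[
\bigoplus_s\H^i_{X_s}(X,\cF)\to\H^i(X,\cF)\to\H^i(X_\eta,\cF)
\]
shows that $X$ is small, and Theorem \ref{thm:B} applies.
\end{proof}

The bound in the corollary cannot be raised to $4$, as the following example
shows when $k$ is finite.

\begin{ex}\label{ex}
Let $k$ be a field with a quadratic extension, and let $z\in\mathbb P^1_k$ be a
closed point of degree $2$. Let $X=(\mathbb P^1_k\smallsetminus z)^3$, and let $x$
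be a rational point of $X$. Each boundary component of $X$ in $(\mathbb P^1_k)^3$
is a scheme over $k(z)$. So the degree and the Euler characteristic define
homomorphisms $\mathrm{CH}^3(X)\to\Z/2$ and $\K_0(X)\to\Z/2$. They show that
$[x]\notin2\,\mathrm{CH}^3(X)$ and $[\mathcal O_x]\ne0$. On the other hand
$2[x]=0$, since $2[x]$ is rationally equivalent to a boundary point. Hence the
triple $(0,0,[x])$ is not realized by a bundle, while $[\mathcal O_x]$ is a
nonzero class with trivial Chern classes. The Chern class map in rank $3$ is
neither surjective nor injective.
\end{ex}

{\small
\begin{thebibliography}{99}
\bibitem{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).
\bibitem{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, Springer, 1973.
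\bibitem{AF} A.~Asok, J.~Fasel, \emph{A cohomological classification of vector bundles on smooth affine threefolds}, Duke Math. J. 163 (2014).
\bibitem{AHW1} A.~Asok, M.~Hoyois, M.~Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, I: vector bundles}, Duke Math. J. 166 (2017).
\bibitem{AHW2} A.~Asok, M.~Hoyois, M.~Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, II: principal bundles and homogeneous spaces}, Geom. Topol. 22 (2018).
\bibitem{Bass} H.~Bass, \emph{Algebraic $K$-theory}, Benjamin, 1968.
\bibitem{BKSO} A.~J.~Berrick, M.~Karoubi, M.~Schlichting, P.~A.~{\O}stv{\ae}r, \emph{The homotopy fixed point theorem and the Quillen--Lichtenbaum conjecture in Hermitian $K$-theory}, Adv. Math. 278 (2015).
\bibitem{BL} B.~Bhatt, J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.
\bibitem{Bouis1} T.~Bouis, \emph{Motivic cohomology of mixed characteristic schemes}, arXiv:2412.06635.
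\bibitem{Bouis2} T.~Bouis, \emph{Weibel vanishing and the projective bundle formula for mixed characteristic motivic cohomology}, arXiv:2507.16501.
\bibitem{Nine} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, W.~Steimle, \emph{Hermitian $K$-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings}, arXiv:2009.07225.
\bibitem{CHN} B.~Calm\`es, Y.~Harpaz, D.~Nardin, \emph{A motivic spectrum representing hermitian $K$-theory}, arXiv:2402.15136.
\bibitem{DS} R.~K.~Dennis, M.~R.~Stein, \emph{$K_2$ of radical ideals and semi-local rings revisited}, in Lecture Notes in Math. 342, Springer, 1973.
\bibitem{Du} P.~Du, \emph{Enumerating non-stable vector bundles}, Int. Math. Res. Not. (2022).
\bibitem{EHIK} E.~Elmanto, M.~Hoyois, R.~Iwasa, S.~Kelly, \emph{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. 379 (2021).
\bibitem{EM} E.~Elmanto, M.~Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.
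\bibitem{FRS} J.~Fasel, R.~A.~Rao, R.~G.~Swan, \emph{On stably free modules over affine algebras}, Publ. Math. IH\'ES 116 (2012).
\bibitem{FY} J.~Fasel, M.~Yakerson, \emph{Vector bundles on singular surfaces and threefolds}, arXiv:2610.22679.
\bibitem{Gabber} O.~Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. 87 (1994).
\bibitem{Geisser} T.~Geisser, \emph{Motivic cohomology over Dedekind rings}, Math. Z. 248 (2004).
\bibitem{GL} T.~Geisser, M.~Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. 139 (2000).
\bibitem{Gillet} H.~Gillet, \emph{Riemann--Roch theorems for higher algebraic $K$-theory}, Adv. Math. 40 (1981).
\bibitem{HS} F.~Hebestreit, W.~Steimle, \emph{Stable moduli spaces of hermitian forms}, arXiv:2103.13911.
\bibitem{HT} K.~Hutchinson, L.~Tao, \emph{The third homology of the special linear group of a field}, J. Pure Appl. Algebra 213 (2009).
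\bibitem{Karoubi} M.~Karoubi, \emph{Homology of the infinite orthogonal and symplectic groups over algebraically closed fields}, Invent. Math. 73 (1983); \emph{Relations between algebraic $K$-theory and Hermitian $K$-theory}, J. Pure Appl. Algebra 34 (1984).
\bibitem{KK} K.~Kato, T.~Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory 24 (1986).
\bibitem{KS} K.~Kato, S.~Saito, \emph{Global class field theory of arithmetic schemes}, Contemp. Math. 55 (1986).
\bibitem{Kerz} M.~Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. 175 (2009).
\bibitem{Lueders} M.~L\"uders, \emph{On the relative Gersten conjecture for Milnor $K$-theory in the smooth case}, arXiv:2010.02622.
\bibitem{MK} N.~Mohan Kumar, \emph{Stably free modules}, Amer. J. Math. 107 (1985).
\bibitem{MKM} N.~Mohan Kumar, M.~P.~Murthy, \emph{Algebraic cycles and vector bundles over affine three-folds}, Ann. of Math. 116 (1982).
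\bibitem{Morel} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.
\bibitem{MS} M.~P.~Murthy, R.~G.~Swan, \emph{Vector bundles over affine surfaces}, Invent. Math. 36 (1976).
\bibitem{NS} Yu.~P.~Nesterenko, A.~A.~Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).
\bibitem{Quillen} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976).
\bibitem{RO} A.~Rosenschon, P.~A.~{\O}stv{\ae}r, \emph{The homotopy limit problem for two-primary algebraic $K$-theory}, Topology 44 (2005).
\bibitem{Sch17} M.~Schlichting, \emph{Euler class groups and the homology of elementary and general linear groups}, Adv. Math. 320 (2017).
\bibitem{SchSp} M.~Schlichting, \emph{On the homology stability range for symplectic groups}, preprint.
\bibitem{Sch25} M.~Schlichting, \emph{Symmetric versus genuine symmetric forms in Hermitian $K$-theory}, arXiv:2503.14288.
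\bibitem{Suslin} A.~A.~Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra 34 (1984).
\bibitem{Syed} T.~Syed, \emph{A symplectic version of Suslin's $n!$-theorem}, arXiv:2404.07077.
\end{thebibliography}
}

\end{document}
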